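\documentclass[oneside,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage[linktocpage]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newtheorem*{expl}{Example}
\newtheorem*{rmq}{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\by}{\mathbf{y}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

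\title{On the squarefree sieve and the Bertini smoothness theorem for thin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a finitely generated Zariski dense subgroup of $\SL_d(\F_q[t])$ whose adjoint traces are not all $p$-th powers, and let $f$ be a squarefree polynomial function on $\SL_d$ over $\F_q[t]$. We prove that the probability that $f$ takes a squarefree value at the $\ell$-th step of a lazy random walk on $\Gamma$ tends to the density predicted by congruences. The degree of $f$ is arbitrary, and $\Gamma$ may be arbitrarily thin. This is the one-dimensional case of a Bertini smoothness theorem for random products of maps from a variety over $\F_q$ to a simple algebraic group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Our goal is Theorem \ref{sqfree}, which we obtain as a special case of Theorem \ref{main}.

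A squarefree polynomial with integer coefficients is expected to take squarefree values with the frequency dictated by congruences modulo squares of primes. In arbitrary degree this is known only under the \emph{abc} conjecture \cite{Gr98}, \cite{Po03}. Over $\F_q[t]$ it is a theorem of Ramsay \cite{Ra92} and Poonen \cite{Po03}. There the square of a prime divides $a$ exactly when the prime divides both $a$ and $a'$, which is a condition of codimension two. Poonen's Bertini theorem over finite fields \cite{Po04} is a counterpart in higher dimension, with smooth hypersurfaces in place of squarefree polynomials.

In these results the variable runs through a box in an additive group. In the affine sieve of Bourgain, Gamburd and Sarnak \cite{BGS10} it runs through a finitely generated matrix group $\Gamma$. This group may be \emph{thin}, that is, of infinite index in the integral points of its Zariski closure. The affine sieve produces values with few prime factors, but it leaves open the density of squarefree values. On words of length $\ell$, expansion controls moduli up to $e^{\varepsilon\ell}$, while the values have size $e^{C\ell}$. The usual ways of treating large primes are to add a $p$-th power to the variable or to let one coordinate vary alone, and both lead out of $\Gamma$. We solve the problem over function fields. Over $\Z$ it remains open.

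\subsection{Main theorems}
Let $\F_q$ be a finite field of characteristic $p$. Let $G$ be a connected, absolutely almost simple algebraic group over $\F_q$, with Lie algebra $\g$. Throughout the paper we assume that, over $\overline{\F}_q$, \emph{the conjugates of any one root space span $\g$}. This holds for $\SL_d$ in every characteristic, because nilpotent matrices of rank one span $\mathfrak{sl}_d$. It also holds whenever the adjoint representation is absolutely irreducible, in particular in very good characteristic.

Let $X=\Spec R$ be a smooth irreducible affine variety over $\F_q$ of dimension $n\geq 1$. An element $\gamma\in G(R)$ is a morphism $X\to G$, and it has an adjoint trace $\tr\Ad\gamma\in R$. For $G=\SL_d$ this is $\tr(\gamma)\tr(\gamma^{-1})-1$.

\begin{defi}
A subgroup $\Gamma\subset G(R)$ is \emph{separating} if, at every non-closed point $\xi\in X$,
\begin{enumerate}
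\item[i)] the image of $\Gamma$ in $G(\kappa(\xi))$ is Zariski dense;
\item[ii)] the differentials of the functions $\tr\Ad\gamma$, $\gamma\in\Gamma$, span $\Omega^1_X\otimes\kappa(\xi)$.
\end{enumerate}
\end{defi}
This condition replaces very ampleness. For $n=1$ it says that $\Gamma$ is Zariski dense and that some adjoint trace is not a $p$-th power.

Let $\mu$ be a finitely supported probability measure on $G(R)$, and let $\Gamma$ be the group generated by its support. We call $\mu$ \emph{lazy} if $\mu(1)>0$. We write $g_\ell$ for a product of $\ell$ independent elements of law $\mu$. Let $\widehat\Gamma$ be the closure of the image of $\Gamma$ in $\prod_{x\in|X|}G(R/\m_x^2)$.

Let $V\subset X\times G$ be a closed subscheme of pure codimension $c\geq1$. For $\gamma\in G(R)$, let $\gamma^{-1}(V)\subset X$ be the pullback of $V$ along the graph of $\gamma$. We count the empty scheme as smooth of any dimension. An element of $G(R/\m_x^2)$ is \emph{good} if the corresponding pullback of $V$ to $\Spec(R/\m_x^2)$ is empty or has a tangent space of dimension $n-c$. The density predicted by congruences is
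\[
\rho(\Gamma,V)=\mathrm{Haar}\,\{(h_x)\in\widehat\Gamma\ ;\ h_x\text{ is good for every }x\}.
\]

\begin{thm}\label{main}
Assume that $\mu$ is lazy, that $\Gamma$ is separating, and that the locus where $V$ is not smooth over $\F_q$ has dimension less than $\dim G$. Then
\[
\lim_{\ell\to\infty}\Pb\big(g_\ell^{-1}(V)\text{ is smooth of dimension }n-c\big)=\rho(\Gamma,V).
\]
\end{thm}

\begin{thm}\label{sqfree}
Let $X$ be a curve, for instance $R=\F_q[t]$. Assume that $\mu$ is lazy, that $\Gamma$ is Zariski dense, and that some adjoint trace of $\Gamma$ is not a $p$-th power. Let $f\in R[G]$ be non-zero with $R[G]/(f)$ reduced. Then
\[
\lim_{\ell\to\infty}\Pb\big(f(g_\ell)\text{ generates a squarefree ideal}\big)
=\mathrm{Haar}\,\{(h_x)\in\widehat\Gamma\ ;\ f(h_x)\neq0\text{ in }R/\m_x^2\text{ for every }x\}.
\]
\end{thm}
\begin{proof}
The scheme $V=\{f=0\}$ is reduced of dimension $\dim G$, or empty. Since $\F_q$ is perfect, its non-smooth locus has smaller dimension. The scheme $\Spec R/(f(\gamma))$ is smooth of dimension zero exactly when $f(\gamma)$ generates a squarefree ideal. So Theorem \ref{main} applies.
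\end{proof}

\begin{cor}\label{euler}
In the situation of Theorem \ref{main}, assume that $\widehat\Gamma$ is open in $\prod_xG(R/\m_x^2)$. Then for some finite set $S\subset|X|$ we have
\[
\rho(\Gamma,V)=\rho_S\prod_{x\notin S}\rho_x .
\]
Here $\rho_x$ is the proportion of good elements in $G(R/\m_x^2)$, and $\rho_S$ is the proportion of elements with all components good in the image of $\Gamma$ in $\prod_{x\in S}G(R/\m_x^2)$. If $\gamma^{-1}(V)$ is smooth of dimension $n-c$ for one $\gamma\in\Gamma$, then $\rho(\Gamma,V)>0$.

The openness assumption holds if $n=1$, $p\geq5$, $G$ is simply connected and the adjoint traces of $\Gamma$ generate the fraction field of $R$.
\end{cor}

\begin{expl}
Let $p\geq5$, and let $\Gamma\subset\SL_2(\F_p[t])$ be generated by
\[
a=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad b=\begin{pmatrix}1&0\\1&1\end{pmatrix}.
\]
This group is infinite and preserves neither a line nor a pair of lines, so it is Zariski dense. It is thin, since $\SL_2(\F_p[t])$ is not finitely generated. The adjoint traces of $ab$ and $a^{-1}b$ differ by $8t$, and $\tr(ab)^2-4=t(t+4)$. Hence the probability that the discriminant $\tr(g_\ell)^2-4$ is squarefree has a positive limit.
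\end{expl}

\begin{expl}
Let $n$ be arbitrary and $d\geq3$. The subgroup of $\SL_d(R)$ generated by elementary matrices is finitely generated, and it surjects onto $\SL_d$ of every finite quotient of $R$. It is separating, since companion matrices realize every element of $R$ as an adjoint trace. Put $q_x=\#\kappa(x)$. The probability that the upper left entry of $g_\ell$ defines a smooth hypersurface of $X$ tends to
\[
\prod_{x\in|X|}\Big(1-\frac{q_x^{d-1}-1}{q_x^d-1}\,q_x^{-n}\Big).
\]
\end{expl}

\begin{rmq}
Some hypothesis like ii) is needed to obtain squarefree values. If $\Gamma\subset\SL_d(\F_q[t^p])$ and $f$ has coefficients in $\F_q$, then every $f(\gamma)$ is a $p$-th power. For $\SL_2$ in characteristic $2$ condition ii) never holds, so that case is not covered.
\end{rmq}

\subsection{Comparison with earlier results}
The model for Theorem \ref{main} is the following statement.

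\begin{thm}[Poonen, Theorem 1.1 of \cite{Po04}]
Let $X$ be a smooth quasi-projective subscheme of dimension $n$ of a projective space over $\F_q$. The proportion of forms of degree $D$ which cut $X$ in a smooth scheme of dimension $n-1$ tends to $\zeta_X(n+1)^{-1}$ as $D\to\infty$.
\end{thm}

The product in our second example tends to this value as $d\to\infty$. Bucur and Kedlaya \cite{BK12} treated complete intersections. These proofs, like that of the squarefree theorem in \cite{Po03}, separate a function from its derivatives by adding $p$-th powers, so they need a linear space of parameters. We keep Poonen's division of the closed points into three ranges and his use of first derivatives. Our estimates in the two upper ranges are different.

For groups over $\Z$, the affine sieve \cite{BGS10}, \cite{SS13} gives almost prime values. Bourgain and Kontorovich \cite{BK17} obtained many squarefree values of $\tr^2-4$ on the semigroups attached to continued fractions with bounded partial quotients. Their result is a lower bound, and it requires a large alphabet. Browning and Gorodnik \cite{BG17} counted $k$-free values on all the integral points of a symmetric variety, for $k$ large. We know of no earlier theorem, over any global field, that gives the density of squarefree values of an arbitrary polynomial on a thin group.

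We need to know that a random walk leaves hypersurfaces of large degree exponentially fast. Becker and Breuillard \cite{BB25} prove this, with strong uniformity, for semisimple groups. Our walk takes place in a group of jets, which is perfect but not semisimple. We derive the estimate for it from Breuillard's strong Tits alternative \cite{Br08}. For Theorem \ref{sqfree} the classical Tits alternative is enough. No expansion property of finite quotients is used.

\subsection{Method of proof}
The first jet of $g_\ell$ is a random walk on a group $H$. The scheme $g_\ell^{-1}(V)$ can only be singular where the graph of this jet meets a fixed subset $Y\subset X\times H$ with $\dim Y<\dim H$. We therefore need a version of Ekedahl's sieve \cite{Ek91} for the walk.

We attach to each closed point $x$ a \emph{level} $i(x)$, such that a long walk meets $Y$ above $x$ with probability at most $2^{-i(x)}$. Write a random word as $uv$, and take $K$ independent samples $u_k$ of $u$. Linear algebra, as in Siegel's lemma, gives a polynomial of small degree vanishing on all the translates $u_k^{-1}Y$. Its value at $v$ is a function on $X$ which vanishes wherever one of the words $u_kv$ meets $Y$. With high probability this function is not zero.

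Applied to tuples of words, this construction shows that there are $O(2^{(1-\varepsilon)i})$ points of level $i$. For points of very large level we use several polynomials at once. Different samples then meet $Y$ at different points, and B\'ezout's theorem leaves room for far fewer than $K$ such points.

Bounding a set of primes by the size of one auxiliary quantity is the principle of Gallagher's larger sieve \cite{Ga71}. Walsh \cite{Wa14} combined this principle with Siegel's lemma. Kozma and Lubotzky \cite{KL18} used B\'ezout's theorem to control the zero sets of random words.

\subsection{Organization of the paper}
Section \ref{jets} introduces the group of jets and states the sieve estimate. Section \ref{degrees} contains two lemmas on degrees. Points of small level are counted in Section \ref{small}, and points of large level are excluded in Section \ref{large}. Section \ref{final} completes the proofs. The escape from hypersurfaces is proved in Appendix \ref{app}.

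\subsection{Notation}
\begin{enumerate}
\item $|X|$ is the set of closed points of $X$, and $\kappa(x)$ is the residue field at $x$.
\item For a reduced closed subscheme $Z\subset\A^N$, we let $\deg Z$ be the sum of the degrees of the projective closures of its irreducible components. We write $\Oc(Z)_{\leq L}$ for the space of restrictions of polynomials of degree at most $L$, and $h_Z(L)$ for its dimension.
\item A \emph{word of length $s$} is a product of $s$ elements of the support of $\mu$. A \emph{random word of length $s$} is a copy of $g_s$.
\item Implied constants may depend on the fixed varieties, groups and embeddings, and on $\mu$. They never depend on auxiliary subvarieties or words.
\end{enumerate}

\section{Jets of separating groups}\label{jets}

\subsection{Basic properties}
In this subsection we assume that $\Omega^1_X$ is free, and we fix a basis $\partial_1,\dots,\partial_n$ of the derivations of $R$. Let $H$ be the algebraic group over $\F_q$ defined by
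\[
H(B)=G\big(B[\epsilon_1,\dots,\epsilon_n]/(\epsilon_1,\dots,\epsilon_n)^2\big).
\]
Thus $H=G\ltimes\g^n$ is smooth and connected, of dimension $m=(n+1)\dim G$. Its derived group contains $G$ and all conjugates of the root spaces in $\g^n$, so $H$ is perfect. The ring homomorphism $a\mapsto a+\sum\partial_i(a)\epsilon_i$ induces a homomorphism $j:G(R)\to H(R)$.

\begin{prop}\label{dense}
If $\Gamma$ is separating, then the image of $j(\Gamma)$ in $H(\kappa(\xi))$ is Zariski dense for every non-closed point $\xi$.
\end{prop}
\begin{proof}
We work with points over an algebraic closure $F$ of $\kappa(\xi)$. Let $B$ be the closure of the image. By i) it surjects onto $G$, so $U=B\cap(\g\otimes F^n)$ is an additive subgroup stable under $G$.

Let $T$ be a maximal torus of $G$, with Lie algebra $\mathfrak t$. Each root space $\g_\alpha$ is a non-trivial simple module over the group ring $\F_p[T(F)]$. These modules are pairwise non-isomorphic. Indeed, non-proportional roots have different kernels, and an isomorphism $\g_\alpha\simeq\g_{-\alpha}$ would make inversion a field automorphism of $F$. Decomposing $U$ into isotypic components, we get
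\[
U=U_0\oplus\bigoplus_\alpha\g_\alpha\otimes E_\alpha ,
\]
where $U_0\subset\mathfrak t\otimes F^n$ and the $E_\alpha$ are linear subspaces of $F^n$. Since the conjugates of $\g_\alpha$ span $\g$, we have $U\supset\g\otimes E_\alpha$. Hence all the $E_\alpha$ are equal to one subspace $E$, and it suffices to show that $E=F^n$.

Suppose that a non-zero linear form $\lambda$ vanishes on $E$. It induces a homomorphism $H(F)\to G(F[\epsilon])=G\ltimes\g$, where $\epsilon^2=0$. Let $B'$ be the image of $B$. Then $U'=B'\cap\g$ is stable under $G$ and contained in $\mathfrak t$. Conjugation by root subgroups shows that $d\alpha$ vanishes on $U'$ for every root $\alpha$. So the subgroup $U'$ acts trivially in the adjoint representation on $\g\otimes F[\epsilon]$.

Let $\tau(h)$ be the coefficient of $\epsilon$ in $\tr\Ad h$. This is a regular class function on $G\ltimes\g$. Take $h\in B'$ with semisimple image in $G$, and let $h=h_sh_u$ be its Jordan decomposition. Then $h_u\in U'$, and $h_s$ is conjugate in $G\ltimes\g$ to an element of $T(F)$. Therefore $\tau(h)=\tau(h_s)=0$. Such elements $h$ are dense in $B'$, because $B'\to G$ is open. So $\tau$ vanishes on $B'$. This means that $\sum_i\lambda_i\partial_i(\tr\Ad\gamma)$ vanishes at $\xi$ for all $\gamma\in\Gamma$, which contradicts ii).
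\end{proof}

\begin{lem}\label{badjets}
Let $V$ be as in Theorem \ref{main}. There is a closed subset $Y\subset X\times H$ with $\dim Y<m$ and the following property. If $\gamma\in G(R)$ and $x$ is a closed point of $\gamma^{-1}(V)$ at which this scheme is not smooth of dimension $n-c$, then $(x,j(\gamma)(x))\in Y$.
\end{lem}
\begin{proof}
A geometric point of $X\times H$ is a triple $(x,g,A)$, where $A:T_xX\to T_gG$ is linear. Let $Y$ be the closure of the set of triples with $(x,g)\in V$ for which either $V$ is not smooth at $(x,g)$, or the graph of $A$ is not transverse to $V$. The stated property is clear.

Triples of the first kind form a set of dimension less than $\dim G+n\dim G=m$. For a triple of the second kind there is a non-zero conormal vector $(\lambda,\lambda')\in T_x^*X\oplus T_g^*G$ of $V$ with $\lambda+\lambda'A=0$. This forces $\lambda'\neq0$, so the equation imposes $n$ independent conditions on $A$. Conormal directions form a projective space of dimension $c-1$. These triples therefore form a set of dimension at most
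\[
(n+\dim G-c)+(c-1)+(n\dim G-n)=m-1.\qedhere
\]
\end{proof}

\subsection{The sieve estimate}
The next statement does not involve derivatives, and $X$ need not be smooth in it.

\begin{prop}\label{sieve}
Let $H$ be a smooth connected perfect group of dimension $m$ over $\F_q$ which is an extension of $G$ by a vector group. Let $X=\Spec R$ be reduced and of finite type over $\F_q$. Let $\mu$ be a finitely supported probability measure on $H(R)$ whose support generates a Zariski dense subgroup of $H(\kappa(\xi))$ for every non-closed $\xi\in X$. Let $Y\subset X\times H$ be closed, with $\dim Y<m$.

Then there are numbers $\varepsilon_x\geq0$ with $\sum_{x\in|X|}\varepsilon_x<\infty$ such that, for every $A>0$ and uniformly in $\Sigma\subset|X|$,
\[
\Pb\big(g_\ell(x)\in Y_x\text{ for some }x\in\Sigma\big)\leq\sum_{x\in\Sigma}\varepsilon_x+O_A(\ell^{-A}).
\]
\end{prop}

We keep these hypotheses in Sections \ref{small} and \ref{large} and in the appendix. We fix a closed embedding $H\subset\SL_e$. Polynomials on $H$ are polynomials in the matrix entries.

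\section{Degrees and Hilbert functions}\label{degrees}
We use B\'ezout's inequality $\deg(Z\cap Z')\leq\deg Z\cdot\deg Z'$ for closed subsets of an affine space \cite[Example 12.3.1]{Fu98}. The two lemmas below are standard.

\begin{lem}\label{bezout}
Let $Z$ be irreducible, and let $Z'\subset Z$ be the zero set of a family of polynomials of degree at most $L$, where $L\geq1$. Then $\deg Z'\leq L^{\dim Z}\deg Z$.
\end{lem}
\begin{proof}
If $Z'\neq Z$, choose a member of the family which is non-zero on $Z$. It cuts out a set of smaller dimension and of degree at most $L\deg Z$. Apply induction to the components of this set.
\end{proof}

\begin{lem}\label{hilbert}
For $Z\subset\A^N$ and integers $L\geq1$, $L'\geq0$, we have $h_Z(L+L')\leq\exp(NL'/L)\,h_Z(L)$.
\end{lem}
\begin{proof}
The number $h_Z(L)$ counts the monomials of degree $L$ in $N+1$ variables which lie outside an initial ideal of the projective closure of $Z$. These monomials are stable under division. Sum the exponent $\alpha_i$ over all such monomials $x^\alpha$ of degree $L+1$ and all $i$. Grouping the terms according to $x^\alpha/x_i$ gives
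\[
(L+1)h_Z(L+1)\leq(L+N+1)h_Z(L).
\]
The lemma follows by iteration.
\end{proof}

\section{Points of small level}\label{small}
In this section and the next, $X$ is integral of dimension $n\geq1$, and $Y$ dominates $X$. The generic fiber of $Y$ then has dimension at most $m-n-1$.

\subsection{Elimination of translations}
Put $r=2m+1$. Let $\Y\subset X\times H^r$ be the closure of the set of points
\[
(x,\ ay_1b,\dots,ay_rb),\qquad a,b\in H,\quad y_1,\dots,y_r\in Y_x .
\]
Its generic fiber has dimension at most
\[
\delta:=2m+r(m-n-1)=rm-(rn+1).
\]
We apply Noether normalization to this fiber, and we replace $X$ by a dense affine open subset on which the following holds:
\begin{equation}\label{finite}
\Oc(\Y)\text{ is a finite module over }R[z_1,\dots,z_\delta]\text{ for some }z_1,\dots,z_\delta\in\Oc(\Y).
\end{equation}
We then fix a closed embedding of $X$ in an affine space. The entries of a word of length $s$, and those of its inverse, have degree $O(s)$. We write $\by$ for the matrix coordinates on $H^r$.

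\begin{lem}\label{aux}
There is a constant $C_1$ with the following property. Let $Z\subset X$ be irreducible and closed, with generic point $\xi$. Let $\bu_1,\dots,\bu_K$ be $r$-tuples of words of length $s$, and put $D=\lceil C_1K^{1/(rn+1)}\rceil$. Then there is $P\in\Oc(Z)[\by]$, of degree at most $D$ in $\by$ and with coefficients of degree $O(D(s+1))$, such that
\begin{enumerate}
\item[i)] $P$ does not vanish identically on $H^r_{\kappa(\xi)}$;
\item[ii)] $P(x;\cdot)$ vanishes on $\bu_k(x)^{-1}\Y_x$ for all $k$ and all $x\in|Z|$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose module generators $\omega_1=1,\omega_2,\dots$ in \eqref{finite}, and express the product of each coordinate with each $\omega_i$ in terms of them. Iterating these relations, we write every monomial in $\by$ of degree at most $D$, restricted to $\Y$, as a combination of $O(D^\delta)$ functions $z^\alpha\omega_i$. The coefficients lie in $R$ and have degree $O(D)$. Fix one such expression for each monomial and extend it $R$-linearly.

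Choose $rm$ of the coordinates $\by$ which are algebraically independent on $H^r$. We look for $P$ as a polynomial of degree at most $D$ in these coordinates, with coefficients in $\Oc(Z)_{\leq L}$. Any non-zero such $P$ satisfies i), and the space of candidates has dimension $\binom{D+rm}{rm}h_Z(L)$.

Expand $P(x;\bu_k(x)^{-1}\by)$ in the functions $z^\alpha\omega_i$. If $L$ is a large enough constant multiple of $D(s+1)$, all the coefficients lie in $\Oc(Z)_{\leq2L}$. Their vanishing implies ii). By Lemma \ref{hilbert}, it amounts to
\[
O\big(KD^\delta h_Z(2L)\big)=O\big(KD^\delta h_Z(L)\big)
\]
linear conditions. Since $rm-\delta=rn+1$, a non-zero solution exists when $C_1$ is large.
\end{proof}

\subsection{The number of points of a given level}
For $x\in|X|$ and $s\geq0$, set
\[
\theta_x(s)=\sup_{a,b\in H(\overline{\kappa(x)})}\Pb\big(a\,g_s(x)\,b\in Y_x\big).
\]
Conditioning on the last step shows that $\theta_x$ is non-increasing. Let $C_0$ and $\beta$ be the constants of Proposition \ref{escape}. Choose an integer $\sigma\geq1$ such that
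\begin{equation}\label{sigma}
rC_0\lceil C_12^i\rceil\exp\big(-\beta\sigma(2i+1)\big)\leq2^{-r-2}\qquad\text{for all }i\geq0,
\end{equation}
and put $s_i=\sigma i^2$.

\begin{defi}
The \emph{level} $i(x)$ is the least $i\geq0$ such that $\theta_x(s_{i+1})>2^{-i-1}$. It is infinite if there is no such $i$.
\end{defi}
By definition,
\begin{equation}\label{level}
\theta_x(s)\leq2^{-i}\qquad\text{whenever }i\leq i(x)\text{ and }s\geq s_i .
\end{equation}

\begin{lem}\label{onecut}
There are numbers $L_i=O\big((i+1)^22^{ir/(rn+1)}\big)$ with the following property. Let $Z\subset X$ be irreducible, closed and of positive dimension, and let $\Sigma\subset|Z|$ be a finite set of points of level $i$. Then some non-zero element of $\Oc(Z)_{\leq L_i}$ vanishes on at least $2^{-r-2}\#\Sigma$ points of $\Sigma$.
\end{lem}
\begin{proof}
Put $K=2^{ir}$. Let $\bu_1,\dots,\bu_K$ be $r$-tuples of random words of length $s_i$, and let $\bv$ be an $r$-tuple of random words of length $s_{i+1}-s_i$. All these words are independent. We say that $x\in\Sigma$ is \emph{hit} if $\bu_k(x)\bv(x)\in\Y_x$ for some $k$.

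Fix $x\in\Sigma$, and choose $a,b$ with $\Pb(a\,g_{s_{i+1}}(x)\,b\in Y_x)>2^{-i-1}$. Let $\lambda(\bv)$ be the probability, given $\bv$, that all $r$ components of $a\,\bu_1(x)\bv(x)\,b$ lie in $Y_x$. The mean of $\lambda$ is at least $2^{-r}/K$, while $\lambda\leq1/K$ by \eqref{level}. Given $\bv$, the point $x$ is hit with probability at least
\[
1-(1-\lambda)^K\geq K\lambda/2 .
\]
So $x$ is hit with probability at least $2^{-r-1}$.

Take the polynomial $P$ of Lemma \ref{aux}, chosen as a function of the $\bu_k$ only. The function $\varphi(x)=P(x;\bv(x))$ on $Z$ vanishes at every point which is hit. Its degree is $O(D(i+1)^2)$, where $D=\lceil C_12^{ir/(rn+1)}\rceil$.

Apply Proposition \ref{escape} at the generic point of $Z$ to the $r$ components of $\bv$, one after another. By \eqref{sigma}, we get $\Pb(\varphi=0)\leq2^{-r-2}$. Hence each $x\in\Sigma$ is hit, with $\varphi\neq0$, with probability at least $2^{-r-2}$. Averaging over $\Sigma$ gives an outcome with the required property.
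\end{proof}

\begin{prop}\label{count}
The number of points of level $i$ is $O\big((i+1)^{2n}\,2^{i-i/(rn+1)}\big)$. In particular,
\[
\sum_{x\in|X|}2^{-i(x)}<\infty .
\]
\end{prop}
\begin{proof}
We claim that an irreducible closed subset $Z$ contains at most $(2^{r+2}L_i)^{\dim Z}\deg Z$ points of level $i$. This is clear in dimension zero. In positive dimension, take any finite set of such points. By Lemma \ref{onecut}, a proportion at least $2^{-r-2}$ of them lies in a subset of pure dimension $\dim Z-1$ and of degree at most $L_i\deg Z$. The claim follows by induction. Now take $Z=X$.
\end{proof}

\section{Points of large level}\label{large}
Let $\ell$ be large and put $I=\lfloor\ell^{1/3}\rfloor$. We say that a closed point has \emph{large level} if $i(x)\geq I$. Since $s_I=o(\ell)$, such a point satisfies
\begin{equation}\label{light}
\theta_x(s)\leq2^{-I}\qquad\text{for all }s\geq2^{-m-2}\ell .
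\end{equation}
We regard $X\times H$ as a closed subset of some $\A^N$.

\begin{prop}\label{high}
Let $0\leq h\leq m-1$ and $A\geq1$ be integers. The following holds for all $\ell$ large enough in terms of $h$ and $A$. Let $W\subset Y$ be irreducible and closed, with $\dim W\leq h$. Let $2^{h-m}\ell\leq s\leq\ell$, and let $a$ be a word of length $\ell-s$. Then
\[
\Pi:=\Pb\big(a(x)g_s(x)\in W_x\text{ for some }x\text{ of large level}\big)\leq\ell^{-A}\deg W .
\]
\end{prop}
\begin{proof}
If $W$ lies above a closed point, then $\Pi\leq2^{-I}$ by \eqref{light}. This includes the case $h=0$. We argue by induction on $h$, for all $A$ at once, and we may assume that the generic point of $W$ lies above a non-closed point. Let $\kappa$ be the function field of $W$. Put
\[
\eta=\ell^{-A-1},\qquad B=m(m+1)(A+2),\qquad K=\ell^B .
\]
Take independent random words $u_1,\dots,u_K$ of length $\lfloor s/2\rfloor$ and $v$ of length $\lceil s/2\rceil$. We view $v$ as a map $W\to H$. Define maps $z_k:W\to H$ and closed subsets $W_k\subset W$ by
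\[
z_k(x,y)=u_k(x)^{-1}a(x)^{-1}y,\qquad W_k=\{z_k=v\}.
\]
Let $E_k$ be the event that $W_k$ has a closed point above a point of large level. Each $E_k$ has probability $\Pi$. We shall bound the number of $k$ for which $E_k$ occurs.

\medskip
\emph{Step 1. The first jets at the points $z_k$ are independent.}
Choose $D_0=O(K^{1/m})$ with $\binom{D_0+m}{m}\geq K$, and put $D=2D_0+1$. Regard the $z_k$ as points of $H(\kappa)$. For each $k$ there is a polynomial $Q_k$ over $\kappa$ of degree at most $D_0$ which is non-zero on $H_\kappa$ and vanishes at all $z_{k'}$ with $k'\neq k$. We choose it as a function of these $u_{k'}$ only.

Let $E$ be the event that $Q_k(z_k)\neq0$ for all $k$. The value $Q_k(z_k)$ is a polynomial of degree at most $eD_0$ in $u_k$, and this polynomial is non-zero on $H_\kappa$. By Proposition \ref{escape}, $1-\Pb(E)$ is exponentially small in $\ell$.

Assume that $E$ holds. Let $\mathcal V$ be the space of polynomials over $\kappa$ of degree at most $D$ in the matrix entries, and let $M$ be its dimension. The products of $Q_k^2$ with polynomials of degree at most one show that
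\[
\mathcal V\longrightarrow\bigoplus_{k=1}^K\Oc_{H_\kappa,z_k}/\m_{z_k}^2
\]
is surjective. So the subspace $\mathcal V_0$ of polynomials vanishing at every $z_k$ has dimension $M-K$, and it surjects onto $\bigoplus_kT^*_{z_k}H$.

\medskip
\emph{Step 2. Polynomials with coefficients of small degree span most of $\mathcal V_0$.}
Monomials of degree at most $D$ in the entries of $z_k$, or of $v$, lie in $\Oc(W)_{\leq L'}$ for some $L'=O(D\ell)$. Put
\[
L=\lceil NL'/\eta\rceil=O(K^{1/m}\ell^{A+2}).
\]
Let $\mathcal R\subset\mathcal V_0$ be the $\F_q$-subspace of polynomials with coefficients in $\Oc(W)_{\leq L}$. By Lemma \ref{hilbert},
\[
\dim_{\F_q}\mathcal R\geq Mh_W(L)-Kh_W(L+L')\geq(M-K-2\eta K)\,h_W(L).
\]
Let $M'$ be the dimension of the $\kappa$-span of $\mathcal R$. The projection of this span to a suitable set of $M'$ coefficients is injective, so $\dim_{\F_q}\mathcal R\leq M'h_W(L)$. The span therefore has codimension at most $2\eta K$ in $\mathcal V_0$.

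Call $k$ \emph{regular} if the differentials of the elements of $\mathcal R$ span $T^*_{z_k}H$. By Step 1, at most $2\eta K$ indices are not regular. For a regular $k$, choose $P_{k,1},\dots,P_{k,m}\in\mathcal R$ with independent differentials at $z_k$. Let $b_k\in\Oc(W)$ be their Jacobian determinant at $z_k$, with respect to a fixed basis of left invariant vector fields on $H$. Then $b_k$ is non-zero and has degree at most $2mL$. All these choices depend only on $u_1,\dots,u_K$.

\medskip
\emph{Step 3. A single set of small degree contains all the $W_k$.}
Put
\[
W^*=\{w\in W\ ;\ P(w;v(w))=0\text{ for all }P\in\mathcal R\}.
\]
This set contains every $W_k$. By Lemma \ref{bezout}, it has at most $(2L)^{m-1}\deg W$ irreducible components.

Let $k$ be regular, and let $w\in W_k$ satisfy $b_k(w)\neq0$. The subscheme $T\subset W\times H$ defined by $P_{k,1},\dots,P_{k,m}$ is \'etale over $W$ at $(w,z_k(w))$. So its section $z_k$ is an open immersion near $w$. The graph of $v$ over $W^*$ lies in $T$ and passes through $(w,z_k(w))$. Hence $W^*$ and $W_k$ coincide near $w$. In particular, every irreducible component of $W_k$ through $w$ is an irreducible component of $W^*$.

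\medskip
\emph{Step 4. Counting.}
When $E_k$ occurs, choose a closed point $w_k\in W_k$ above a point of large level, and a component $C_k$ of $W_k$ through $w_k$. We make these choices as functions of $(u_k,v)$. On the event $E$, each $k$ for which $E_k$ occurs is of one of the following types.
\begin{enumerate}
\item The index $k$ is not regular. There are at most $2\eta K$ such indices.
\item The index $k$ is regular and $b_k(w_k)=0$. Condition on $u_1,\dots,u_K$. Apply the induction hypothesis to the components of $\{b_k=0\}$, with the word $au_k$, the random word $v$ and the exponent $A'=B+2A+3$. For a given $k$, this type has probability at most $2mL\,\ell^{-A'}\deg W$.
\item We have $w_k\in W_{k'}$ for some $k'\neq k$. Condition on $(u_k,v)$, which fixes $w_k$, and recall that $W\subset Y$. By \eqref{light}, for a given $k$ this type has probability at most $K2^{-I}$.
\item None of the above holds. By Step 3, the sets $C_k$ of this type are components of $W^*$. They are distinct, since $C_k=C_{k'}$ would give $w_k\in W_{k'}$.
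\end{enumerate}
Take the expected number of $k$ for which $E_k$ occurs, and divide by $K$. We obtain
\[
\Pi\leq\big(1-\Pb(E)\big)+2\eta+2mL\,\ell^{-A'}\deg W+K2^{-I}+\frac{(2L)^{m-1}}{K}\deg W .
\]
Here
\[
L^{m-1}/K=O\big(K^{-1/m}\ell^{m(A+2)}\big)=O(\ell^{-A-2}).
\]
So every term is $O(\ell^{-A-1}\deg W)$ once $\ell$ is large, uniformly in $W$, $a$ and $s$. This completes the induction.
\end{proof}

\section{Final step}\label{final}

\subsection{Proof of Proposition \ref{sieve}}
\begin{proof}
The hypotheses pass to locally closed affine subschemes of $X$, and the conclusion is additive over finite partitions of $X$. By Noetherian induction, it suffices to treat one non-empty affine open subset. So we may assume that $X$ is integral. If $X$ is a point, take $\varepsilon_x=1$. If $Y$ does not dominate $X$, shrink $X$ so that $Y$ is empty. Otherwise shrink $X$ so that \eqref{finite} holds, and take $\varepsilon_x=2^{-i(x)}$.

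These numbers are summable by Proposition \ref{count}. If $i(x)<I$ and $\ell\geq s_I$, then $\Pb(g_\ell(x)\in Y_x)\leq\varepsilon_x$ by \eqref{level}. For the remaining points, apply Proposition \ref{high} to each irreducible component of $Y$, with $h=m-1$ and $s=\ell$. Together these points contribute $O_A(\ell^{-A})$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
\begin{proof}
Since $X\times G$ is smooth, every component of $\gamma^{-1}(V)$ has dimension at least $n-c$. So $\gamma^{-1}(V)$ is smooth of dimension $n-c$ exactly when $\gamma$ is good modulo $\m_x^2$ for all $x$.

Cover $X$ by finitely many affine open subsets on which $\Omega^1_X$ is free. By Proposition \ref{dense} and Lemma \ref{badjets}, we can apply Proposition \ref{sieve} to $j_*\mu$ on each of them. We get a summable family $(\varepsilon_x)$ such that
\begin{equation}\label{tail}
\limsup_{\ell\to\infty}\Pb\big(g_\ell\text{ is not good at some }x\in\Sigma\big)\leq\sum_{x\in\Sigma}\varepsilon_x\qquad\text{for all }\Sigma\subset|X|.
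\end{equation}

Fix $M$. Since $\mu$ is lazy, the law of $g_\ell$ converges to the uniform law on the image of $\Gamma$ in the finite group $\prod_{\deg x\leq M}G(R/\m_x^2)$. So the probability that $g_\ell$ is good at all points of degree at most $M$ tends to the Haar measure $\rho^{(M)}$ of the corresponding subset of $\widehat\Gamma$. By \eqref{tail}, every limit point of the probability in the theorem lies between $\rho^{(M)}-\sum_{\deg x>M}\varepsilon_x$ and $\rho^{(M)}$. Both numbers tend to $\rho(\Gamma,V)$ as $M\to\infty$.
\end{proof}

\begin{rmq}
Laziness was used only for convergence on finite groups. For an arbitrary finitely supported $\mu$, the estimate \eqref{tail} is unchanged, and Theorems \ref{main} and \ref{sqfree} hold for the Ces\`aro means.
\end{rmq}

\subsection{Proof of Corollary \ref{euler}}
\begin{proof}
An open subgroup of the product contains $\prod_{x\notin S}G(R/\m_x^2)$ for some finite $S$. This gives the formula. For $x\notin S$, the estimate \eqref{tail} with $\Sigma=\{x\}$ gives $1-\rho_x\leq\varepsilon_x$. So the product is positive as soon as each factor is. This is the case if some $\gamma\in\Gamma$ is good at every point.

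The last assertion follows from Pink's strong approximation theorem \cite[Theorem 0.2]{Pi00}, which we use in the following form. Let $G$ be simply connected and absolutely almost simple over a global field of characteristic at least $5$. Let $\Gamma$ be a finitely generated Zariski dense subgroup whose adjoint traces generate the field. Then the closure of $\Gamma$ is open in the adelic points of $G$ away from the places where $\Gamma$ is unbounded. In our situation $\Gamma$ is bounded at every place of $X$.
\end{proof}

\appendix
\section{Escape from hypersurfaces}\label{app}
We keep the hypotheses of Proposition \ref{sieve}, and we write $\pi:H\to G$ for the projection.

\begin{prop}\label{escape}
There are $C_0,\beta>0$ with the following property. Let $\xi\in X$ be non-closed, and let $F$ be a field containing $\kappa(\xi)$. Let $P$ be a polynomial over $F$ of degree at most $D$, where $D\geq1$, which is non-zero on $H_F$. Then for all $s\geq0$,
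\[
\Pb\big(P(g_s(\xi))=0\big)\leq C_0D\exp(-\beta s).
\]
\end{prop}

We may assume that $F$ is algebraically closed, and we identify groups with their $F$-points. We need two known results. The first is Kesten's theorem \cite{Ke59} that simple random walk on a free group $\langle a,b\rangle$ has spectral radius $\sqrt3/2$. It implies that, if this group acts freely on a set $\Omega_0$, then
\begin{equation}\label{kesten}
\max\big(\|a\Phi-\Phi\|,\|b\Phi-\Phi\|\big)\geq\tfrac12\|\Phi\|\qquad\text{for all }\Phi\in\ell^2(\Omega_0).
\end{equation}
The second is the strong Tits alternative.

\begin{thm}[Breuillard, Theorem 1.1 of \cite{Br08}]\label{tits}
For every $d$ there is an integer $N_d$ with the following property. Let $F$ be any field, and let $S\subset\mathrm{GL}_d(F)$ be a finite symmetric set containing $1$. If $\langle S\rangle$ is not virtually solvable, then $S^{N_d}$ contains two elements which freely generate a free group.
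\end{thm}

When $X$ is a curve there is only one point $\xi$, and the original theorem of Tits \cite{Ti72} can be used instead.

\subsection{Cosets of subgroups}
\begin{lem}\label{gap}
For every $k$ there is $\varepsilon>0$, independent of $F$, with the following property. Let $S\subset H(F)$ be a symmetric set of at most $k$ elements which contains $1$ and generates a Zariski dense subgroup. Let $J\neq H$ be a closed subgroup. Then every unit vector $\phi\in\ell^2(H/J)$ satisfies $\max_{s\in S}\|s\phi-\phi\|\geq\varepsilon$.
\end{lem}
\begin{proof}
Put $\Omega=H/J$, and let $J_\omega$ be the stabilizer of $\omega\in\Omega$. Let $\varepsilon_0$ be the maximum in the statement, and put $c_1=k^{-m/2}/2$. We may assume that $m\varepsilon_0\leq c_1$.

Every connected closed normal subgroup $B\neq H$ lies in $\ker\pi$. Otherwise $\pi(B)=G$, and $H/B$ would be a non-trivial abelian quotient of the perfect group $H$.

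For $\omega\in\Omega$, consider the decreasing groups $B_i=\big(\bigcap_{s\in S^i}J_{s\omega}\big)^\circ$. Since $\dim B_0<m$, we have $B_i=B_{i+1}$ for some $i<m$. Then $B_i\subset sB_is^{-1}$ for all $s\in S$. So $B_i$ is normalized by a dense subgroup, hence by $H$. It follows that $B_m\subset\ker\pi$.

Now let $B$ be any connected closed subgroup not contained in $\ker\pi$, and put $\Omega_B=\{\omega\ ;\ B\not\subset J_\omega\}$. By the previous paragraph, the sets $s\Omega_B$ with $s\in S^m$ cover $\Omega$. The restriction of $\phi$ to one of them has norm at least $k^{-m/2}$. Therefore
\begin{equation}\label{mass}
\|1_{\Omega_B}\phi\|\geq k^{-m/2}-m\varepsilon_0\geq c_1 .
\end{equation}

Let $\Omega_0\subset\Omega^m$ be the set of tuples whose stabilizer has identity component in $\ker\pi$. This set is stable under $H$. Draw $\omega_1,\dots,\omega_m$ independently with law $|\phi|^2$. As long as the identity component of the common stabilizer is not in $\ker\pi$, the next point lowers its dimension with probability at least $c_1^2$, by \eqref{mass}. Hence $\Phi=1_{\Omega_0}\phi^{\otimes m}$ satisfies
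\[
\|\Phi\|\geq c_1^m,\qquad\|s\Phi-\Phi\|\leq m\varepsilon_0\quad\text{for }s\in S .
\]

Fix an embedding $G\subset\mathrm{GL}_d$. By Theorem \ref{tits}, there are $a,b\in S^{N_d}$ whose images in $G$ freely generate a free group. Stabilizers of points of $\Omega_0$ have finite image in $G$, so $\langle a,b\rangle$ acts freely on $\Omega_0$. Now \eqref{kesten} gives $N_d\,m\,\varepsilon_0\geq c_1^m/2$.
\end{proof}

Apply the lemma to the set consisting of $1$, the support of $\mu$ evaluated at $\xi$, and its inverses. Put $\nu=(\delta_1+\mu)/2$. By the parallelogram law, the norm of $\nu$ on $\ell^2(H/J)$ is at most $1-\mu_0\varepsilon^2/8$, where $\mu_0$ is the smallest non-zero mass of $\mu$. The binomial expansion gives $\mu^{*s}\leq(2s+1)\nu^{*2s}$. Hence there is $\beta_0>0$ such that
\begin{equation}\label{coset}
\Pb\big(g_s(\xi)\in hJ\big)=O\big(\exp(-\beta_0s)\big),
\end{equation}
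uniformly in $\xi$, $F$, $h\in H$ and closed $J\neq H$. The same bound holds for right cosets, which are left cosets of conjugate subgroups.

\subsection{Proof of Proposition \ref{escape}}
As in \cite{BB25}, we deduce the case of subvarieties from that of subgroups.
\begin{proof}
We show by induction on $i<m$ that there is $\beta_i>0$ such that
\[
\Pb\big(g_s(\xi)\in W\big)=O\big(\deg W\cdot\exp(-\beta_is)\big)
\]
for all closed $W\subset H_F$ of dimension at most $i$. We may assume that $W$ is irreducible. The case $i=0$ is \eqref{coset} with $J$ trivial.

Let $u,u'$ and $v$ be independent random words evaluated at $\xi$. The first two have length $\lfloor s/2\rfloor$, and the third has length $\lceil s/2\rceil$. By the Cauchy--Schwarz inequality,
\[
\Pb(uv\in W)^2\leq\Pb\big(v\in u^{-1}W\cap u'^{-1}W\big).
\]
The two translates are equal only if $u'\in Ju$, where $J\neq H$ is the stabilizer of $W$ under left translation. This event is bounded by \eqref{coset}. Otherwise their intersection has dimension less than $i$. Translations are linear in the matrix entries, so the intersection has degree at most $(\deg W)^2$. By induction,
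\[
\Pb(uv\in W)^2=O\big(\exp(-\beta_0s/2)+(\deg W)^2\exp(-\beta_{i-1}s/2)\big),
\]
which proves the claim. Finally, the zero set of $P$ in $H_F$ has dimension less than $m$ and degree at most $D\deg H$.
\end{proof}

\end{document}
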